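\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\G}{\mathbb G}
\newcommand{\Hn}{\mathbb H_n}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}
\newcommand{\bV}{\mathbf V}
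\newcommand{\an}{\mathsf a}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Tracy--Widom Universality for Sums of Independent\\ or Locally Dependent Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the largest eigenvalues of a sum of independent, or locally dependent, $n\times n$ random matrices have Tracy--Widom fluctuations. Nothing is assumed about the entrywise structure of the summands. The covariance of the sum must be comparable to that of the GOE or the GUE, the edge of its free model must be regular, and the summands must have Hilbert--Schmidt norm at most $n^{-1/3-\kappa}$. The exponent $1/3$ is optimal, and the centering is the free edge plus an explicit third-cumulant term. Gaussian comparison for such sums, so far known for the location of the spectrum, therefore holds at the scale of the fluctuations. The theorem applies to matrices whose entries are non-linear functions of an iid field, to irreducible blocks of random Cayley graphs, to sparse Pauli Hamiltonians and to samples from $2$-designs. The comparison uses no local law. We realize the sum on a bosonic Fock space, where its non-Gaussian part becomes a small perturbation in the sense of quadratic forms.
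\end{abstract}

\noindent{\small\textit{Mathematics Subject Classification:} 60B20, 60G60, 46L54, 47A12.}

\section{Introduction and main results}

The extreme eigenvalues of a large random matrix can be studied at two levels of precision. One may ask where they lie, or one may ask for the law of their fluctuations. For the first question there is now a theory of great generality. The spectrum of a Gaussian matrix is close to that of a free model \cite{BBvH,BCSvH}, and the spectrum of a sum of small independent matrices is close to that of the Gaussian matrix with the same mean and covariance \cite{BvH,Tropp}. Van Werde and Sanders \cite{VWS} obtained a version of the second principle for Markovian sums. Banna, Dabo and Merlev\`ede \cite{BDM} extended it to matrices whose entries are non-linear functions of an iid field. The strength of these results is that they apply to models with very little structure. Their resolution, however, is about $n^{-1/6}$ for matrices of Wigner type, whereas the largest eigenvalue fluctuates on the scale $n^{-2/3}$. Brailovskaya and van Handel \cite[Remark~1.1]{BvH} raise the problem of universality at the scale of the fluctuations for generally structured models, and note that even a conjecture is missing.

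For the second question, the Tracy--Widom law has been established one class of models at a time. These include Wigner matrices \cite{Soshnikov,EYY,LeeYin}, sparse matrices \cite{EKYY,LSsparse}, deformed matrices \cite{LSdeformed}, random regular graphs \cite{HMY}, and matrices whose correlations decay with the distance between entries \cite{AC,AEKS}. The proofs expand moments or resolvents in a distinguished basis, in which the entries are independent or nearly so. A general sum of random matrices has no such basis.

We answer the second question for general sums whose covariance is of mean-field type. The summands may be locally dependent, and apart from their covariance we only use their size.

\paragraph{The model:}
Let $\Hn$ be the space of real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) $n\times n$ matrices. We consider a finite sum
\begin{equation}\label{model}
\X_n=Z_0+\sum_{i\in\mathcal I}Z_i ,
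\end{equation}
where $Z_0\in\Hn$ is deterministic and the $Z_i$ are centered random elements of $\Hn$. All these objects depend on $n$. We assume that $\mathcal I$ carries a dependency graph of maximal degree at most $\Delta-1$: two subfamilies of $(Z_i)$ are independent when their index sets are disjoint and not joined by an edge. Independent summands correspond to $\Delta=1$.

Let $\G_n=Z_0+\sum_{b\le d}g_bA_b$, with $d=\dim\Hn$ and $g_b$ iid standard Gaussian, be the Gaussian matrix with the mean and covariance of $\X_n$. Let $\X_n^\free=Z_0\otimes1+\sum_bA_b\otimes s_b$, where $(s_b)$ is a free semicircular family with trace $\tau$. Put
\[
E_n=\lambda_{\max}(\X_n^\free),\qquad
M(E)=(\mathrm{id}\otimes\tau)\big[(E-\X_n^\free)^{-1}\big]\quad(E>E_n),\qquad
\cS(P)=\sum_bA_bPA_b .
\]
Our assumptions involve constants $K\ge1$ and $\kappa>0$ that do not depend on $n$.
\begin{itemize}
\item[(A1)] \emph{Covariance.} For all $P\in\Hn$,
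\[
\frac{\|P\|_\HS^2}{Kn}\le\Var\Tr(P\X_n)\le\frac{K\|P\|_\HS^2}{n},
\qquad
\sum_{i}\Var\Tr(PZ_i)\le\frac{K\|P\|_\HS^2}{n}.
\]
\item[(A2)] \emph{Regular edge.} $\|Z_0\|\le K$, and $\|M(E)\|\le K$ for all $E>E_n$.
\item[(A3)] \emph{Size of the summands.} $\Delta^2\max_i\|Z_i\|_\HS\le n^{-1/3-\kappa}$ almost surely.
\end{itemize}
For independent summands the last inequality in (A1) repeats the previous one. Condition (A2) is the usual way of excluding outliers; see \cite{AEKS}.

Set $M=\lim_{E\downarrow E_n}M(E)$. By Lemma~\ref{transfer} below, there is a unique $\Pi>0$ with $\tr\Pi=1$ and $\cS(M\Pi M)=\Pi$. Writing $Y=\X_n-Z_0$, define
\begin{equation}\label{constants}
\varpi(P)=\frac{\tr(M\Pi MP)}{\tr(M\Pi M)},\qquad
\mu_n=\varpi\big(\E[YMYMY]\big),\qquad
\gamma_n=\frac{\tr(M\Pi M)}{(\tr[(M\Pi)^3])^{1/3}} .
\end{equation}
Finally, let $W_n$ be a GOE ($\beta=1$) or GUE ($\beta=2$) matrix with off-diagonal variance $1/n$. The Airy$_\beta$ points $\mathfrak a_1>\mathfrak a_2>\cdots$ are the joint limit in law of the variables $n^{2/3}(\lambda_j(W_n)-2)$. In particular, $\mathfrak a_1$ has the Tracy--Widom law $\mathrm{TW}_\beta$.

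\begin{theorem}\label{main}
Let $\X_n$ be defined by \eqref{model} and assume {\rm(A1)--(A3)}. Then, for every fixed $k$,
\[
\Big(\gamma_n\,n^{2/3}\big(\lambda_j(\X_n)-E_n-\mu_n\big)\Big)_{1\le j\le k}\ \Longrightarrow\ (\mathfrak a_j)_{1\le j\le k}
\qquad\text{as }n\to\infty .
\]
The same convergence holds for $\G_n$, with $\mu_n$ replaced by $0$.
\end{theorem}

\begin{remark}\label{isotropic}
If $Z_0=0$ and $\E\X_n^2=\sigma^2I$, then $\X_n^\free$ is semicircular and {\rm(A2)} follows from {\rm(A1)}. In this case $E_n=2\sigma$, $M=\sigma^{-1}I$, $\Pi=I$, $\gamma_n=\sigma^{-1}$ and $\mu_n=\sigma^{-2}\E\tr\X_n^3$.
\end{remark}

\begin{remark}
The exponent $1/3$ in {\rm(A3)} cannot be lowered. Take a symmetric matrix whose independent entries equal $\pm n^{-1/3}$ with probability $n^{-1/3}/2$ each, and $0$ otherwise. Then {\rm(A1)} and {\rm(A2)} hold, $\|Z_i\|_\HS\le\sqrt2\,n^{-1/3}$, $E_n=2$ and $\mu_n=0$. By \cite{LSsparse}, $n^{2/3}(\lambda_1-2)$ converges to $\mathfrak a_1+1$ rather than to $\mathfrak a_1$.
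\end{remark}

In the three examples below, $N\ge n^{5/3+\epsilon}$ for some fixed $\epsilon>0$. Thus the number of summands may be much smaller than the dimension of $\Hn$.

\medskip\noindent\textbf{Example 1.} \emph{(Random Cayley graphs)}
Let $\pi$ be an irreducible unitary representation, of dimension $n$, of an arbitrary finite group. Assume that $\pi$ is real ($\beta=1$) or inequivalent to its conjugate ($\beta=2$). For iid uniform group elements $h_1,\dots,h_N$, the matrix
\[
\X_n=\frac1{\sqrt{2N}}\sum_{i=1}^N\big(\pi(h_i)+\pi(h_i)^*\big)
\]
is a block of the normalized adjacency matrix of the random Cayley graph. By Schur's orthogonality relations it has the covariance of $W_n$. Moreover $\|Z_i\|_\HS\le\sqrt{2n/N}$ and $\mu_n=O(N^{-1/2})$. Hence $n^{2/3}(\lambda_1(\X_n)-2)\Rightarrow\mathrm{TW}_\beta$ along any sequence of groups and representations with $n\to\infty$.

\medskip\noindent\textbf{Example 2.} \emph{(Sparse Pauli Hamiltonians)}
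Let $n=2^q$, and let $P_1,\dots,P_N$ be iid uniform tensor products of $q$ Pauli matrices (the identity included), each with an independent random sign. Then $\X_n=N^{-1/2}\sum_iP_i$ has the covariance of the GUE, and $\|Z_i\|_\HS=\sqrt{n/N}$. So $n^{2/3}(\lambda_1(\X_n)-2)\Rightarrow\mathrm{TW}_2$.

\medskip\noindent\textbf{Example 3.} \emph{(Designs)}
Let $y_1,\dots,y_N$ be independent unit vectors in $\C^n$ such that $\E(y_iy_i^*)^{\otimes2}$ is the same as for the uniform law on the sphere. Put $\X_n=(nN)^{-1/2}\sum_i(ny_iy_i^*-I)$. Condition (A1) holds once we add $n$ independent summands $\pm n^{-3/2}I$, which move the spectrum by $O_{\mathbb P}(1/n)$. Here the third cumulant matters, and we obtain $n^{2/3}(\lambda_1(\X_n)-2-\sqrt{n/N})\Rightarrow\mathrm{TW}_2$.

\medskip
The matrices of \cite{BDM} are treated in Section~\ref{fields}. In contrast with \cite{BvH,BDM}, our results are asymptotic, concern the extreme edges only, and require a nondegenerate covariance.

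\paragraph{Notation:}
Eigenvalues are listed in decreasing order. We write $\|\cdot\|$, $\|\cdot\|_\HS$ and $\|\cdot\|_1$ for the operator, Hilbert--Schmidt and trace norms, and $\tr=n^{-1}\Tr$. The constants $c,C,C_1,\dots$ depend only on $K$ and $\kappa$. A parameter $t\ge1$ will be fixed as $n\to\infty$, and $\lesssim$ denotes an inequality up to a constant that may also depend on $t$. All estimates are meant for $n$ large, depending on $t$. We may assume $\kappa\le1/6$, and we put
\[
\eta=n^{-1/3},\qquad\rho=n^{-\kappa}.
\]

\section{Intermediate results and strategy of the proof}\label{strategy}

Define
\[
\X_n^\circ=\X_n-\big(\varpi(\X_n-Z_0)+\mu_n\big)I,\qquad \xi(P)=n^{2/3}(P-E_n).
\]
Theorem~\ref{main} will be deduced from the following comparison of edge statistics.

\begin{theorem}\label{comparison}
Assume {\rm(A1)--(A3)}. Let $f:\R\to\R$ be bounded and continuous, with support bounded from below. For every $r\ge1$, the sequence $\E[(\Tr f(\xi(\G_n)))^r]$ is bounded, and
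\[
\E\big[(\Tr f(\xi(\X_n^\circ)))^r\big]-\E\big[(\Tr f(\xi(\G_n)))^r\big]\longrightarrow0 .
\]
\end{theorem}

The proof follows the scheme
\[
\X_n^\circ\ \longrightarrow\ \bG+\bV\ \longrightarrow\ \bG\ \longrightarrow\ \G_n ,
\]
where $\bG$ and $\bV$ are deterministic operators on a Fock space. The first and last arrows are identities between moments. The middle arrow is a perturbation argument. Polynomials of degree of order $n^{1/3}$ resolve the edge on the scale $n^{-2/3}$, as in Sodin's work \cite{Sodin}. We therefore only need states with $O(n^{1/3})$ particles. On such states, $\bV$ is small relative to the energy defined by $E_n-\bG$.

We begin with some consequences of (A1). The upper bound gives, for every complex matrix $P$,
\begin{equation}\label{cov}
\sum_b|\Tr(PA_b)|^2\le\frac Kn\|P\|_\HS^2,\qquad \|\cS(P)\|\le\frac Kn\|P\|_1 .
\end{equation}
The second inequality follows from the first by taking $P$ of rank one and using Cauchy--Schwarz. The lower bound allows us to write $\G_n=G_0+\sqrt{c_0}\,W_n$, where $c_0=1/(2K)$ and $G_0$ is Gaussian and independent of $W_n$. If $\cS_0$ is the covariance map of $G_0$, then
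\begin{equation}\label{split}
\cS(P)=\cS_0(P)+c_0\tr(P)I+c_0(2-\beta)P^T/n .
\end{equation}
In particular $c_0\tr(P)I\le\cS(P)\le K\tr(P)I$ for $P\ge0$. Our first lemma describes the map $\cT(P)=\cS(MPM)$. It is proved in Appendix~\ref{apptransfer}.

\begin{lemma}\label{transfer}
Under {\rm(A1)}, $\tr M(E)^2\le1/c_0$ for all $E>E_n$. Under {\rm(A1)} and {\rm(A2)},
\begin{equation}\label{dyson}
M^{-1}+Z_0+\cS(M)=E_nI,\qquad cI\le M\le KI ,
\end{equation}
and $\cT$ has a unique positive fixed point $\Pi$ with $\tr\Pi=1$. Moreover $cI\le\Pi\le CI$, $\varpi\circ\cT=\varpi$ and $\|\cT^k(I)\|\le C$ for all $k$. If $P$ is Hermitian and $\varpi(P)=0$, then $\|\cT^k(P)\|\le Ce^{-ck}\|P\|$.
\end{lemma}

It follows that $c\le\gamma_n\le C$ and $|\varpi(P)|\le Cn^{-1/2}\|P\|_\HS$. By (A1),
\begin{equation}\label{scalar}
\Var\varpi(\X_n)=\sum_b\varpi(A_b)^2\le Cn^{-2}.
\end{equation}

\paragraph{The Fock model.}
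Fix $t\ge1$ and let $D=2\lceil t/\eta\rceil$. Let $\mathfrak h$ be a finite-dimensional Euclidean space with an orthonormal basis $(e_b)$ that contains $e_1,\dots,e_d$. Each $e_b$ has an integer weight $\omega_b\ge1$, with $\omega_b=1$ for $b\le d$, and we write $\omega=\mathrm{diag}(\omega_b)$. For $u\in\mathfrak h$ put $A(u)=\sum_{b\le d}u_bA_b$.

Let $\cF$ be the space of complex polynomials in variables $(z_b)$, in which the monomials are orthogonal and $\|z^\alpha\|^2=\alpha!$. The operator $\an^*(u)$ of multiplication by $\sum u_bz_b$ has adjoint $\an(u)=\sum u_b\,\partial/\partial z_b$, and $[\an(v),\an^*(u)]=\la v,u\ra$. We write $\an_b=\an(e_b)$. Let $\cF_D$ be the span of the monomials of weight $\sum\alpha_b\omega_b\le D$.

Put $\cH=M_n(\C)\otimes\cF$ and $\cH_D=M_n(\C)\otimes\cF_D$. Here $M_n(\C)$ has the Hilbert--Schmidt inner product, and matrices act on it by left multiplication. The map $\iota f=I\otimes f$ computes traces, since $\iota^*(P\otimes y)\iota=\Tr(P)y$. Define
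\[
\bC=\sum_{b\le d}A_b\otimes\an_b^*,\qquad \bG=Z_0+\bC+\bC^* .
\]
Given finitely many vectors $u_x,v_x\in\mathfrak h$ and a family $T=(T_x)$ of Hermitian matrices, put
\[
\bN[T]=\sum_xT_x\otimes\an^*(u_x)\an(v_x).
\]
We call $T$ \emph{admissible} if
\begin{equation}\label{admissible}
\max_x\|T_x\|_\HS\le C\rho\eta,\qquad
\Big\|\sum_x\big(\|A(u_x)\|^2+\|A(v_x)\|^2\big)T_x^2\Big\|\le C\rho^2\eta^2 .
\end{equation}
Infinitely divisible laws are classically represented by sums of creation, annihilation and preservation operators \cite{HP}. The next proposition does the same for $\X_n$, at the price of self-adjointness.

\begin{proposition}\label{fock}
There exist $\mathfrak h$, vectors $u_x,v_x$ and an admissible family $T$ with the following properties.
\begin{itemize}
\item[(i)] Each $\an^*(u_x)\an(v_x)$ changes the weight by at most one, and
\[
\sum_xu_xu_x^*\le\omega,\quad \sum_xv_xv_x^*\le\omega,\quad
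\sum_{x:A(v_x)\ne0}u_xu_x^*\le I,\quad \sum_{x:A(u_x)\ne0}v_xv_x^*\le I .
\]
\item[(ii)] Let $\mathbf X=\bG+\bN[T]$, viewed as a matrix of operators on $\cF$. For $m\le D$,
\[
\E\big[(\X_n)_{p_1q_1}\cdots(\X_n)_{p_mq_m}\big]=\la1,\mathbf X_{p_1q_1}\cdots\mathbf X_{p_mq_m}1\ra .
\]
The same identity holds for $\G_n$ and $\bG$.
\end{itemize}
\end{proposition}

The entries of $\X_n^\circ$ are affine functions of those of $\X_n$. Hence $\X_n^\circ$ is represented in the same sense by $\bG+\bV$, where
\begin{equation}\label{defV}
\bV=\bN[T^\circ]-\mu_n-\sum_{b\le d}\varpi(A_b)(\an_b+\an_b^*),\qquad T_x^\circ=T_x-\varpi(T_x)I .
\end{equation}
The direct bound on the norm of $\bV$ is of order $\rho$, far above the scale $\eta^2$ of the fluctuations. We measure $\bV$ in other norms. Let $\bB=M\bC$ and $\nabla=1-\bB$, and define
\[
\|\psi\|_\cE=\eta\|\psi\|+\|\nabla\psi\|,\qquad
\|\psi\|_*=\eta\|\psi\|+\inf_{f\in\cF_D}\big(\|\nabla\psi-M\iota f\|+\eta^{-1}\|f\|\big).
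\]
The first norm is the energy norm of $E_n-\bG$. The second is adapted to the computation of traces. Since $\|\iota\|=\eta^{-3/2}$,
\begin{equation}\label{norms}
c\big(\eta\|\psi\|+\eta^{1/2}\|\nabla\psi\|\big)\le\|\psi\|_*\le\|\psi\|_\cE .
\end{equation}
The central estimate of the paper is the following.

\begin{proposition}\label{form}
For all $\phi,\psi\in\cH_D$,
\begin{equation}\label{negligible}
|\la\phi,\bV\psi\ra|+|\la\phi,\bV^*\psi\ra|\lesssim\rho\,\|\phi\|_\cE\|\psi\|_* .
\end{equation}
\end{proposition}

This confines the numerical range of $\bG+\bV$ to a thin sector, and leads to a comparison of polynomial statistics. For suitable constants $C_1,C_2$ and a polynomial $p$, let
\[
\Sigma_t=\big\{C_1t-x(1+\vartheta):\ 1\le x\le C_2n^{2/3},\ \vartheta\in\C,\ |\vartheta|\le\sqrt\rho\big\},\qquad
\|p\|_t=\sup_{z\in\Sigma_t}(1+|z|)^2|p(z)| .
\]

\begin{proposition}\label{poly}
Fix $r$ and $t$. If the polynomials $p_1,\dots,p_r$ have total degree at most $tn^{1/3}$, then
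\begin{gather*}
\Big|\E\prod_{j\le r}\Tr p_j(\xi(\G_n))\Big|\le(Ct^5)^r\prod_{j\le r}\|p_j\|_t,\\
\Big|\E\prod_{j\le r}\Tr p_j(\xi(\X_n^\circ))-\E\prod_{j\le r}\Tr p_j(\xi(\G_n))\Big|\le C_{t,r}\sqrt\rho\,\prod_{j\le r}\|p_j\|_t .
\end{gather*}
\end{proposition}

Propositions~\ref{fock}--\ref{poly} and Theorem~\ref{comparison} are proved in Section~\ref{proofs}.

\section{The Gaussian model and the proof of Theorem~\ref{main}}

\subsection{The edge of the Gaussian model}
The correlations of $\G_n$ need not decay in any basis, so \cite{AEKS} does not apply to it directly. We condition on $G_0$ and use two known results.

\smallskip\noindent\emph{Deformed Gaussian ensembles} (\cite[Theorem~2.7]{AEKS}; see also \cite{LSdeformed}).
Let $V_n\in\Hn$ be deterministic with $\|V_n\|\le C$. Suppose that the minimizer $w_n$ of $F_n(w)=w+c_0\tr(w-V_n)^{-1}$ on $(\lambda_1(V_n),\infty)$ satisfies $w_n\ge\lambda_1(V_n)+c$. Then, jointly for $j\le k$,
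\begin{equation}\label{deformed}
\frac{n^{2/3}\big(\lambda_j(V_n+\sqrt{c_0}W_n)-F_n(w_n)\big)}{c_0\,(\tr[(w_n-V_n)^{-3}])^{1/3}}\Longrightarrow\mathfrak a_j .
\end{equation}
The boundedness assumption of \cite{AEKS} holds near this edge. Indeed, the solution of the Dyson equation is $(z-c_0m(z)-V_n)^{-1}$, where $m$ is the Cauchy transform of the free convolution, and $m$ is uniformly H\"older continuous \cite{Biane}.

\smallskip\noindent\emph{Intrinsic freeness} (\cite[Theorems~2.1 and~2.8]{BBvH}).
Let $G$ be a Gaussian matrix satisfying \eqref{cov}. With probability tending to one, its spectrum lies within $o(1)$ of that of $G^\free$. Moreover, the expected Cauchy transform of $G$ differs from that of $G^\free$ by at most $Cn^{-1}|\Im z|^{-5}$. By the Helffer--Sj\"ostrand formula and the Gaussian Poincar\'e inequality, it follows that
\begin{equation}\label{freeness}
\tr f(G)=(\tr\otimes\tau)f(G^\free)+O_{\mathbb P}(1/n),
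\end{equation}
uniformly over $f$ in bounded subsets of $C_c^\infty(\R)$.

\begin{proposition}\label{gaussian}
Under {\rm(A1)} and {\rm(A2)}, $\gamma_nn^{2/3}(\lambda_j(\G_n)-E_n)\Rightarrow\mathfrak a_j$ jointly for $j\le k$.
\end{proposition}

\begin{proof}
Let $G_1=G_0+c_0(2-\beta)M^T/n$ and $w_0=E_n-c_0\tr M$. Replacing $G_0$ by $G_1$ moves the eigenvalues by $O(1/n)$. Realize $G_1^\free=\E G_1+\bL+\bL^*$ on the full Fock space, where $\bL$ is the creation part. Then $\bL^*P\bL=\cS_0(P)$ for every matrix $P$. By \eqref{split} and \eqref{dyson}, we have the factorization, as in \cite{Lehner},
\[
w_0-G_1^\free=(1-\bL^*M)M^{-1}(1-M\bL).
\]
Let $\cT_0(P)=\cS_0(MPM)$. By \eqref{split},
\begin{equation}\label{subcritical}
\Pi-\cT_0(\Pi)=c_0\tr(M\Pi M)I+O(1/n).
\end{equation}
Hence $\cT_0(\Pi)\le(1-c)\Pi$, and $\|(M\bL)^k\|^2=\|\cT_0^k(I)\|\le Ce^{-ck}$. It follows that $w_0-G_1^\free\ge c$.

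Put $\Lambda=\sum_{k\ge0}\cT_0^k(I)$. By \eqref{subcritical}, $\Lambda=\Pi/(c_0\tr(M\Pi M))+O(1/n)$. The inverse of $w_0-G_1^\free$ sends the vacuum vector $\Omega$ to the orthogonal sum $\Psi=\sum_k(M\bL)^kM\Omega$, and $(1-\bL^*M)^{-1}\Psi=\Lambda\Psi$. Also, $\cT_0$ is symmetric for the form $\tr(MPMP')$. The numbers $m_j=(\tr\otimes\tau)(w_0-G_1^\free)^{-j}$ are therefore
\[
m_1=\tr M,\quad m_2=\tr(M\Lambda M)=c_0^{-1}+O(1/n),\quad
m_3=\tr[(M\Lambda)^3]=(c_0\gamma_n)^{-3}+O(1/n).
\]

By intrinsic freeness, $\|G_1\|\le C$ and $\lambda_1(G_1)\le w_0-c/2$ with probability tending to one. By \eqref{freeness}, $\tr(w_0-G_1)^{-j}=m_j+O_{\mathbb P}(1/n)$ for $j\le3$. So the function $F_n$ associated with $V_n=G_1$ satisfies $F_n(w_0)=E_n+O_{\mathbb P}(1/n)$, $F_n'(w_0)=O_{\mathbb P}(1/n)$, and $F_n''\ge c$ near $w_0$. Thus $w_n=w_0+O_{\mathbb P}(1/n)$, and we conclude by applying \eqref{deformed} conditionally on $G_1$.
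\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Passing to a subsequence, we may assume $\gamma_n\to\gamma>0$. Let $f$ be as in Theorem~\ref{comparison}. By Proposition~\ref{gaussian}, $\Tr f(\xi(\G_n))$ converges in law to $S_f=\sum_jf(\mathfrak a_j/\gamma)$. Its moments are bounded, so they converge to those of $S_f$. By Theorem~\ref{comparison}, so do the moments of $\Tr f(\xi(\X_n^\circ))$.

The number of Airy points in a half-line $[x,\infty)$ has exponential moments. For $\beta=2$ this holds because the process is determinantal, and the case $\beta=1$ follows from the superposition identity of \cite{FR}. Hence $S_f$ is determined by its moments, and $\Tr f(\xi(\X_n^\circ))\Rightarrow S_f$.

These functions $f$ form a vector space, so the convergence holds jointly for finitely many of them. Approximating indicators of half-lines from above and below, we obtain the joint convergence of the numbers of eigenvalues of $\xi(\X_n^\circ)$ above finitely many levels. This is the joint convergence of its largest eigenvalues. Finally, $\varpi(\X_n-Z_0)=O_{\mathbb P}(1/n)$ by \eqref{scalar}. \qed

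\section{Application to functions of iid random fields}\label{fields}

Let $(\varepsilon_{u,v})_{u,v\in\mathbb Z}$ be iid, and let $X_{k,\ell}=f(\varepsilon_{k-i,\ell-j}:i,j\in\mathbb Z)$ be real and centered. As in \cite{BDM}, let $\X_n$ be the symmetric matrix with $(\X_n)_{k\ell}=n^{-1/2}X_{k,\ell}$ for $\ell\le k\le n$. Put
\begin{gather*}
X^{(m)}_{k,\ell}=\E\big(X_{k,\ell}\mid\varepsilon_{k-i,\ell-j}:|i|,|j|\le m\big),\qquad
\delta(m)=\|X_{0,0}-X_{0,0}^{(m)}\|_{\mathbb L^2},\\
\varsigma(k,\ell)=\E X_{0,0}X_{k,\ell},\qquad
s(x,y)=\sum_{k,\ell}\varsigma(k,\ell)e^{\mathrm i(kx-\ell y)} .
\end{gather*}

\begin{theorem}\label{fieldthm}
Assume that $X_{0,0}$ has moments of all orders, that $\delta(m)$ decays faster than every power of $m$, and that the spectral density $s$ does not vanish. There is a sequence $\gamma_n$, bounded away from $0$ and $\infty$, such that for every fixed $k$,
\[
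\Big(\gamma_nn^{2/3}\big(\lambda_j(\X_n)-\lambda_{\max}(\X_n^\free)\big)\Big)_{j\le k}\Longrightarrow(\mathfrak a_j)_{j\le k},\qquad\beta=1 .
\]
The same convergence holds for $\G_n$.
\end{theorem}

The first two assumptions hold in both the one-directional and the two-directional models of \cite{BDM}, where the entries are bounded and the coupling coefficients decay exponentially.

\begin{proof}
Let $m=\lfloor n^{1/100}\rfloor$. Let $X'$ be the field obtained by truncating $X^{(m)}$ at level $m$ and recentering, and let $\X_n'$ be its matrix. Then $\|X_{0,0}-X'_{0,0}\|_{\mathbb L^2}\le n^{-10}$ for large $n$, so $\E\|\X_n-\X_n'\|_\HS^2\le n^{-19}$. The two Gaussian models can be coupled with the same bound, and the two free models can be realized at distance at most $2n^{-19/2}$ in norm. It is therefore enough to treat $\X_n'$.

Write $\X_n'$ as a sum over $(k,\ell)$, $\ell\le k$. Each summand has Hilbert--Schmidt norm at most $3m/\sqrt n$, and $\Delta\le(4m+1)^2$. This gives (A3). The covariance $\varsigma'$ of $X'$ converges to $\varsigma$ in $\ell^1(\mathbb Z^2)$, so its spectral density converges uniformly to $s$. This gives (A1). Condition (A2) is verified in Appendix~\ref{appregular}.

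It remains to bound $\mu_n$. A third moment of three summands vanishes unless their positions are within distance $4m$ of the first one, say $(k,\ell)$. Such a triple contributes to $\mu_n$ at most eight terms. Each is $O(m^3n^{-5/2})$ times a product of three entries of the bounded matrices $M$ and $M\Pi M$. Among the six indices of these entries, three are translates of $k$ and three are translates of $\ell$. So one entry has an index of each kind, and the sum of its modulus over $(k,\ell)$ is $O(n^{3/2})$. There are $O(m^4)$ relative positions, and we get $\mu_n=O(m^7/n)=o(n^{-2/3})$. Theorem~\ref{main} now gives the result.
\end{proof}

\section{Proofs of the results of Section~\ref{strategy}}\label{proofs}

\subsection{Proof of Proposition~\ref{fock}}

\subsubsection*{Step 1: The cumulants of $\X_n$}
Fix $3\le j\le D$ and $i_1,\dots,i_j\in\mathcal I$. Let $H$ be the graph on $\{1,\dots,j\}$ that joins two elements when their indices are equal or adjacent. For a partition $\pi$ of $\{1,\dots,j\}$, let $(Z_1^\pi,\dots,Z_j^\pi)$ be distributed as $(Z_{i_1},\dots,Z_{i_j})$ on each block, with independent blocks. The joint cumulant of $Z_{i_1},\dots,Z_{i_j}$, as a tensor, can be written
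\[
\sum_\pi c_\pi\,\E[Z_1^\pi\otimes\cdots\otimes Z_j^\pi],\qquad
\sum_\pi|c_\pi|\le2^{j-1}\,\#\{\text{spanning trees of }H\}.
\]
This is the argument of \cite[Chapter~9]{FMN}, which we recall. In the moment--cumulant formula, factor each moment over the connected components of its block. Only partitions $\pi$ into connected sets remain. The coefficient $c_\pi$ is the Ursell function of the quotient graph $H/\pi$, so by Penrose's inequality $|c_\pi|$ is at most the number of spanning trees of $H/\pi$. A pair consisting of $\pi$ and such a tree is determined by a spanning tree of $H$ with a set of marked edges.

Sum, over $i_1,\dots,i_j$ and $\pi$, the laws of $(Z_1^\pi,\mathrm{sgn}(c_\pi)Z_2^\pi,Z_3^\pi,\dots,Z_j^\pi)$ with the weights $|c_\pi|$. By Carath\'eodory's theorem, the resulting measure can be replaced by a finitely supported one with the same moments up to order $j$. We obtain a finite set $\Omega_j$, weights $p_y>0$ and matrices $T_s(y)\in\Hn$ with $\|T_s(y)\|_\HS\le\rho\eta/\Delta^2$, such that the $j$-th cumulant tensor of $\X_n$ is
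\[
\mathcal K_j=\sum_{y\in\Omega_j}p_y\,T_1(y)\otimes\cdots\otimes T_j(y).
\]
There are $j^{j-2}$ trees on $j$ vertices. Given a tree contained in $H$ and one index $i_s$, there are at most $\Delta^{j-1}$ choices for the other indices. Put $q_j=j^{j-2}(2\Delta)^{j-1}$. Then (A1) gives, for all $s\le j$ and $P\in\Hn$,
\begin{equation}\label{marginal}
\sum_yp_y\big(\Tr PT_s(y)\big)^2\le q_j\frac Kn\|P\|_\HS^2,
\qquad\text{and hence}\qquad \sum_yp_yT_s(y)^2\le q_jKI .
\end{equation}

\subsubsection*{Step 2: Construction of the vectors}
By the lower bound in (A1), the map $A:\R^d\to\Hn$ is a bijection. Let $b_j=K^22^jq_j$, and for $y\in\Omega_j$ define $g_y,g_y'\in\R^d$ by
\[
A(g_y)=(p_y/b_j)^{1/2}T_1(y),\qquad A(g'_y)=(p_y/b_j)^{1/2}T_j(y).
\]
Given $w\in\R^d$, take $P\in\Hn$ with $\Tr(PA_b)=w_b$ for all $b$. Then $\|P\|_\HS^2\le Kn\|w\|^2$ by (A1), so \eqref{marginal} gives $\sum_{y\in\Omega_j}\la w,g_y\ra^2\le2^{-j}\|w\|^2$. The same holds for $g_y'$.

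Let $\mathfrak h$ be the orthogonal sum of $\R^d\oplus\R^d$, whose basis vectors have weight one, and of basis vectors $e_{y,s}$ of weight $\omega_{y,s}=\min(s-1,j-1-s)$, for $y\in\Omega_j$, $3\le j\le D$ and $2\le s\le j-2$. The first copy of $\R^d$ is the span of $e_1,\dots,e_d$. The index $x$ runs over the pairs $(y,s)$ with $2\le s\le j-1$. We put
\[
v_{y,2}=(g_y,-g_y),\qquad u_{y,j-1}=(g_y',g_y'),\qquad
u_{y,s}=v_{y,s+1}=\sqrt{\omega_{y,s}}\,e_{y,s}\quad(2\le s\le j-2).
\]
Property (i) follows from the bounds on $g_y,g_y'$ and from $\omega_{y,2}=\omega_{y,j-2}=1$.

The product $w_j=\prod_s\omega_{y,s}$ is at least $(j-3)!/2^{j-3}$. Therefore $\theta_j=(b_j/w_j)^{1/(j-2)}\le C\Delta^2$. Define $T_{y,s}=\theta_jT_s(y)$. Then $\|T_x\|_\HS\le C\rho\eta$, and by \eqref{marginal},
\[
\sum_x\|A(v_x)\|^2T_x^2\le\sum_j\frac{\theta_j^2\rho^2\eta^2}{\Delta^4b_j}\sum_{y\in\Omega_j}p_yT_2(y)^2\le C\rho^2\eta^2I .
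\]
The same bound holds with $u_x$, so $T$ is admissible.

\subsubsection*{Step 3: The moments}
Each entry of $\mathbf X$ is a sum of a constant, a creation operator, an annihilation operator and terms $\an^*(u_x)\an(v_x)$. Commute the annihilation operators to the right in $\la1,\mathbf X_{p_1q_1}\cdots\mathbf X_{p_mq_m}1\ra$. We obtain a sum over the partitions of $\{1,\dots,m\}$ of products over blocks. A block of size one contributes an entry of $Z_0$, and a block of size two contributes an entry of $\sum_bA_b\otimes A_b$. A block of size $j\ge3$, read from right to left, contributes an entry of
\[
\sum_{x_2,\dots,x_{j-1}}\ \prod_{s=2}^{j-2}\la v_{x_{s+1}},u_{x_s}\ra\ A(v_{x_2})\otimes T_{x_2}\otimes\cdots\otimes T_{x_{j-1}}\otimes A(u_{x_{j-1}}).
\]
The vectors $(g,-g)$ and $(g',g')$ are orthogonal. So the only nonzero terms have $x_s=(y,s)$ for a single $y\in\Omega_j$, and their sum is $w_j\theta_j^{j-2}b_j^{-1}\mathcal K_j=\mathcal K_j$. The moment--cumulant formula gives (ii). \qed

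\subsection{Proof of Proposition~\ref{form}}

In this proof and the next, norms of operators refer to their restrictions to vectors of weight at most $2D$. We call an operator \emph{negligible} if it satisfies \eqref{negligible}. Every operator of norm $\lesssim\rho\eta^2$ is negligible.

\subsubsection*{Step 1: Basic estimates}
By Proposition~\ref{fock}(i), for $\psi$ of weight $O(D)$,
\begin{equation}\label{number}
\sum_x\|\an(v_x)\psi\|^2\le CD\|\psi\|^2,\qquad \sum_xA(v_x)^2\le\sum_bA_b^2\le KI ,
\end{equation}
and the same holds for $u_x$. The commutation relations give
\begin{equation}\label{commute}
\an(v)\bB=\bB\,\an(v)+MA(v),\qquad \bC^*P\bC=\cS(P)+\cJ(P),
\end{equation}
where $\cJ(P)=\sum_{b,b'}A_bPA_{b'}\otimes\an_{b'}^*\an_b$. We allow the entries of $P$ to be operators between auxiliary Hilbert spaces. In that case $P^T$ denotes the transpose in the matrix indices only. We claim that
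\begin{equation}\label{swap}
\|\cJ(P)\|\le Ct\eta^2\|P^T\| .
\end{equation}
This is an operator form of the crossing inequality of \cite{BBvH}. It suffices to consider columns $\phi=(\phi_i)$ and $\psi=(\psi_j)$. Put $\Psi_{ijl}=\sum_b(A_b)_{il}\an_b\psi_j$ and $\Phi_{ijl}=\sum_b(A_b)_{jl}\an_b\phi_i$. Then
\[
|\la\phi,\cJ(P)\psi\ra|=\Big|\sum_{i,j,l,l'}\la\Phi_{ijl'},P_{ll'}\Psi_{ijl}\ra\Big|\le\|P^T\|\,\|\Phi\|\,\|\Psi\| .
\]
By \eqref{cov}, the Gram matrix $(\Tr A_bA_{b'})$ has norm at most $K/n$. Hence $\|\Psi\|^2\le\frac Kn\sum_b\|\an_b\psi\|^2\le Ct\eta^2\|\psi\|^2$. The same holds for $\Phi$, which proves \eqref{swap}.

For an ordinary matrix $P$ we now have
\begin{equation}\label{basic}
\|\bC\|\le C,\quad
\|\bB^*P\bB-\cT(P)\|\le Ct\eta^2\|P\|,\quad
\|P\bB\|\lesssim\eta\|P\|_\HS,\quad
\|\bB^*P\iota\|\le C\sqrt t\,\eta\|P\| .
\end{equation}
The first three bounds follow from \eqref{cov}, \eqref{commute} and \eqref{swap}. For the last one, apply the bound on the Gram matrix to $\bB^*P\iota f=\sum_bA_bMP\otimes\an_bf$.

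\subsubsection*{Step 2: The action of $\bN$ on a newly created particle}
In Steps 2 and 3, $T$ is any admissible family and $\bN=\bN[T]$. Put $F_x=T_xMA(v_x)$ and $\bF=\sum_xF_x\otimes\an^*(u_x)$. By \eqref{admissible} and \eqref{number},
\begin{equation}\label{F}
\Big\|\sum_xF_x^*F_x\Big\|+\Big\|\sum_xF_xF_x^*\Big\|\lesssim\rho^2\eta^2,\qquad
\sum_x|\Tr(PF_x)|^2\lesssim\rho^2\eta^2\|P\|_\HS^2 .
\end{equation}
For the last bound we used $|\Tr(PF_x)|\le\|T_x\|_\HS\|MA(v_x)P\|_\HS$. Write $\bF=\sum_b\hat F_b\otimes\an_b^*$ in the basis of $\mathfrak h$. By the third inequality in Proposition~\ref{fock}(i), the family $(\hat F_b)$ is the image of $(F_x)$ under a scalar contraction. So it also satisfies \eqref{F}.

The Cauchy--Schwarz inequality gives $\|\bF\|+\|\bF^T\|\lesssim\sqrt D\,\rho\eta\lesssim\rho\eta^{1/2}$. The commutation relations give
\begin{gather*}
(\bF^*\bF)^T=\Big(\sum_b\hat F_b^*\hat F_b\Big)^T+\bF^T(\bF^T)^*,\\
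\|\bF\iota f\|^2=\sum_b\|\hat F_b\|_\HS^2\|f\|^2+\sum_{b,b'}\Tr(\hat F_b^*\hat F_{b'})\la\an_{b'}f,\an_bf\ra .
\end{gather*}
Since $\bF M\iota f$ is obtained from $\bF\iota f$ by right multiplication by $M$, we deduce that
\begin{equation}\label{F2}
\|(\bF^*\bF)^T\|\lesssim\rho^2\eta,\qquad \|\bF M\iota\|^2\lesssim n\rho^2\eta^2 .
\end{equation}

We claim that $\|\bF\bB\|\lesssim\rho\eta$, which is better by $\eta^{1/2}$ than the bound on $\bF$. Let $U:\cF\to\cF\otimes\cF$ be the isometry $(Uf)(z',z'')=f((z'+z'')/\sqrt2)$. Let $\bF'$ be a copy of $\bF$ acting on the variables $z'$, and $\bB''$ a copy of $\bB$ acting on $z''$. By the chain rule, $\bF\bB=2U^*\bF'\bB''U$. The entries of $Q=M\bF'^*\bF'M$ act on $z'$ only. So \eqref{commute} applies in the variables $z''$, and
\[
(\bF'\bB'')^*(\bF'\bB'')=\cS(Q)+\cJ(Q).
\]
By \eqref{swap} and \eqref{F2}, $\|\cJ(Q)\|\lesssim\rho^2\eta^3$. Let $e_{ij}$ be the matrix units. By \eqref{cov},
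\[
\la\psi,\cS(Q)\psi\ra=\sum_b\|\bF'MA_b\psi\|^2\le\frac Kn\sum_{i,j}\|\bF'Me_{ij}\psi\|^2
\le\frac Kn\|\bF M\iota\|^2\|\psi\|^2\lesssim\rho^2\eta^2\|\psi\|^2 .
\]
This proves the claim.

Writing $\psi=\bB\psi+\nabla\psi$ and using \eqref{norms}, we get $\|\bF\psi\|\lesssim\rho\|\psi\|_*$. By \eqref{commute},
\[
\bN\bB=\bF+\sum_x\an^*(u_x)T_x\bB\,\an(v_x).
\]
By \eqref{number} and \eqref{basic}, the last sum has norm $\lesssim D\max_x\|T_x\bB\|\lesssim\rho\eta$. Our hypotheses are symmetric in $u$ and $v$, so the same argument applies to $\bN^*$. Since also $\|\bN^*\|\lesssim D\rho\eta\lesssim\rho$, we conclude that
\begin{equation}\label{NB}
\|\bN\bB\psi\|\lesssim\rho\|\psi\|_*,\qquad
\|\bN^*\phi\|\le\|\bN^*\bB\phi\|+\|\bN^*\nabla\phi\|\lesssim\rho\|\phi\|_\cE .
\end{equation}

\subsubsection*{Step 3: Approximate invariance under $\cT$}
Put $\mathsf K[T]=\sum_xA(u_x)MT_xMA(v_x)$. By \eqref{number}, this matrix has norm at most $C\max_x\|T_x\|$. We show that the following operators are negligible:
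\begin{itemize}
\item[(a)] $P-\cT(P)$, for every Hermitian matrix $P$ with $\|P\|\lesssim\rho\eta$;
\item[(b)] $\bN[T]-\bN[\cT T]-\mathsf K[T]$, where $\cT T=(\cT(T_x))_x$.
\end{itemize}
By symmetry it suffices to bound the first term in \eqref{negligible}. Write $\nabla\psi=\chi+M\iota f$, with $\|\chi\|+\eta^{-1}\|f\|\le\|\psi\|_*$.

For (a), we have
\[
\la\phi,P\psi\ra-\la\bB\phi,P\bB\psi\ra=\la\nabla\phi,P\psi\ra+\la\bB\phi,P\chi\ra+\la\phi,\bB^*PM\iota f\ra .
\]
By \eqref{basic}, each term on the right is $\lesssim\rho\|\phi\|_\cE\|\psi\|_*$, and $\|\bB^*P\bB-\cT(P)\|\lesssim\rho\eta^3$.

For (b), we start from
\[
\la\phi,\bN\psi\ra-\la\bB\phi,\bN\bB\psi\ra=\la\nabla\phi,\bN\bB\psi\ra+\la\bN^*\phi,\chi\ra+\la\phi,\bN M\iota f\ra .
\]
The first two terms are controlled by \eqref{NB}. By \eqref{number}, the third is $\lesssim D\max_x\|T_xM\|_\HS\|\phi\|\|f\|\lesssim\rho\|\phi\|_\cE\|\psi\|_*$. Next, \eqref{commute} gives
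\begin{align*}
\la\bB\phi,\bN\bB\psi\ra={}&\sum_x\la\an(u_x)\phi,\bB^*T_x\bB\,\an(v_x)\psi\ra+\la\phi,\mathsf K[T]\psi\ra\\
&+\sum_x\la\an(u_x)\phi,\bB^*F_x\psi\ra+\sum_x\la\bB^*T_xMA(u_x)\phi,\an(v_x)\psi\ra .
\end{align*}
By \eqref{basic}, the first sum differs from $\la\phi,\bN[\cT T]\psi\ra$ by $\lesssim D\rho\eta^3\|\phi\|\|\psi\|\lesssim\rho\eta^2\|\phi\|\|\psi\|$.

To bound the first sum on the second line, write
\[
\bB^*F_x\psi=\bB^*T_xMA(v_x)\nabla\psi+\cT(F_x)\psi+\cJ(MF_xM)\psi .
\]
We estimate the three terms in $\ell^2$ with respect to $x$. The first is $\lesssim\rho\eta^2\|\nabla\psi\|$, by \eqref{number} and \eqref{basic}. For the second, \eqref{cov} gives $\|\cT(F_x)\|\le Cn^{-1}\|T_x\|_\HS\|A(v_x)\|_\HS$, and $\sum_x\|A(v_x)\|_\HS^2\le Kn$. So it is $\lesssim\rho\eta^{5/2}\|\psi\|$. For the third, apply \eqref{swap} to the column $(MF_xM)_x$. Its transpose has norm at most $C\|\sum_xF_xF_x^*\|^{1/2}$, so this term is $\lesssim\rho\eta^3\|\psi\|$. By \eqref{number} and \eqref{norms}, it follows that
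\[
\Big|\sum_x\la\an(u_x)\phi,\bB^*F_x\psi\ra\Big|\lesssim\rho\eta\|\phi\|\big(\eta^{1/2}\|\nabla\psi\|+\eta\|\psi\|\big)\lesssim\rho\eta\|\phi\|\,\|\psi\|_* .
\]
By symmetry, the last sum is $\lesssim\rho\eta\|\psi\|\,\|\phi\|_*$. Both bounds are $\lesssim\rho\|\phi\|_\cE\|\psi\|_*$, and (b) is proved.

\subsubsection*{Step 4: Conclusion}
Let $T$ now be the family of Proposition~\ref{fock}, and put $\hat T_x=\sum_{k\ge0}\cT^k(T_x^\circ)$. We have $\varpi(T_x^\circ)=0$. By \eqref{cov}, both $|\varpi(T_x)|$ and $\|\cT(T_x^\circ)\|$ are at most $C\rho\eta/\sqrt n$. Lemma~\ref{transfer} therefore shows that the series converges and that
\[
\|\hat T_x-T_x\|\le C\rho\eta/\sqrt n=C\rho\eta^{5/2}.
\]
Since $\sum_x(\|A(u_x)\|^2+\|A(v_x)\|^2)\le2Kn$, the family $\hat T$ is admissible. As $\hat T-\cT\hat T=T^\circ$, part (b) shows that $\bN[T^\circ]-\mathsf K[\hat T]$ is negligible. So is $\mathsf K[\hat T]-\mathsf K[T]$, whose norm is at most $C\rho\eta^{5/2}$.

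Only blocks of size three contribute to $\mathsf K[T]$, and the construction gives $\mathsf K[T]=\E[YMYMY]$. Thus $P=\mathsf K[T]-\mu_nI$ is Hermitian, with $\varpi(P)=0$ and $\|P\|\le C\rho\eta$. By Lemma~\ref{transfer}, $P=\hat P-\cT(\hat P)$ with $\hat P=\sum_k\cT^k(P)$ and $\|\hat P\|\le C\rho\eta$. By (a), $P$ is negligible.

Finally, by \eqref{scalar}, the last term of \eqref{defV} has norm $\lesssim\sqrt D/n\lesssim\eta^{5/2}\le\rho\eta^2$. Hence $\bV$ is negligible. \qed

\subsection{Proof of Proposition~\ref{poly}}

\subsubsection*{Step 1: Coercivity}
Let $\bH$ and $\bH'$ be the compressions to $\cH_D$ of $E_n+C_1t\eta^2-\bG$ and $E_n+C_1t\eta^2-\bG-\bV$. By \eqref{dyson} and \eqref{commute},
\begin{equation}\label{energy}
\la\phi,\bH\psi\ra=\la\nabla\phi,M^{-1}\nabla\psi\ra+\la\phi,(C_1t\eta^2-\cJ(M))\psi\ra .
\end{equation}
By \eqref{swap}, we can choose $C_1$ so that
\begin{equation}\label{coercive}
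\la\phi,\bH\phi\ra\ge K^{-1}\|\nabla\phi\|^2+\eta^2\|\phi\|^2\ge c\|\phi\|_\cE^2 .
\end{equation}
Put $h=\eta^{-2}\bH$ and $h'=\eta^{-2}\bH'$. Then $1\le h\le C_2n^{2/3}$ by \eqref{basic}, and Proposition~\ref{form} gives
\begin{equation}\label{relative}
|\la\phi,(h'-h)\phi\ra|\lesssim\rho\la\phi,h\phi\ra .
\end{equation}

\subsubsection*{Step 2: The resolvent on the range of $\iota$}
Let $\iota_0$ be the restriction of $\iota$ to $\cF_{D/2}$. We show that
\begin{equation}\label{source}
\|h^{-1}\iota_0\|\le Ct^{3/2},\qquad
\|(h'^{-1}-h^{-1})\iota_0\|+\|((h'^{*})^{-1}-h^{-1})\iota_0\|\lesssim\rho .
\end{equation}
Fix a unit vector $f\in\cF_{D/2}$. Let $L=\lceil1/\eta\rceil$ and $y_k=\bB^kM\iota f$ for $0\le k\le L$. Iterating the second bound in \eqref{basic}, with $\|\cT^i(I)\|\le C$, we obtain
\[
\big|\la y_k,y_{k+j}\ra-\la\cT^k(I)M\iota f,y_j\ra\big|\le Ct\eta^2\sum_{i<k}\|y_i\|\,\|y_{i+j}\| .
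\]
For $j=0$, Gronwall's lemma gives $\|y_k\|^2\le Cn$. For $j\ge1$, the last bound in \eqref{basic} then gives $|\la y_k,y_{k+j}\ra|\le Ct\eta n$. Hence the Gram matrix of $(y_k)_{k\le L}$ has norm at most $Ctn$.

Put $\Psi_0=\sum_{k<L}(1-k/L)y_k\in\cH_D$. Then
\[
\|\Psi_0\|\le C\sqrt t\,\eta^{-2},\qquad
\|\nabla\Psi_0-M\iota f\|=\frac1L\Big\|\sum_{k=1}^Ly_k\Big\|\le C\sqrt t\,\eta^{-1}.
\]
Note that $\la\nabla\phi,\iota f\ra=\la\phi,\iota f\ra-\la\phi,\bB^*\iota f\ra$. So \eqref{energy} and \eqref{basic} yield
\[
|\la\phi,\bH\Psi_0-\iota f\ra|\le Ct^{3/2}\eta^{-1}\|\phi\|_\cE\qquad(\phi\in\cH_D).
\]
Let $\Psi=\bH^{-1}\iota f$. Taking $\phi=\Psi_0-\Psi$ and using \eqref{coercive}, we get $\|\Psi_0-\Psi\|_\cE\le Ct^{3/2}\eta^{-1}$. Therefore $\eta\|\Psi\|\le\|\Psi\|_*\le Ct^{3/2}\eta^{-1}$, which is the first bound in \eqref{source}.

Now let $\phi=\bH'^{-1}\iota f-\Psi$. By \eqref{coercive}, \eqref{relative} and Proposition~\ref{form},
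\[
c\|\phi\|_\cE^2\le|\la\phi,\bH'\phi\ra|=|\la\phi,\bV\Psi\ra|\lesssim\rho\eta^{-1}\|\phi\|_\cE .
\]
Hence $\|\phi\|\lesssim\rho\eta^{-2}$. The same argument applies to $\bH'^*$, and \eqref{source} follows.

\subsubsection*{Step 3: Functional calculus}
Let $p$ be a polynomial and $g(x)=x^2p(C_1t-x)$. We use Crouzeix's inequality, in the form proved in \cite{CP}: for any matrix $Q$, $\|g(Q)\|$ is at most $1+\sqrt2$ times the maximum of $|g|$ on the numerical range of $Q$.

Put $h_\zeta=h+\zeta(h'-h)$ for $\zeta\in\C$. By \eqref{relative}, there is $c_t>0$ such that the numerical range of $C_1t-h_\zeta$ lies in $\Sigma_t$ whenever $|\zeta|\le c_t\rho^{-1/2}$. On this disc, $\|g(h_\zeta)\|\le Ct^2\|p\|_t$. By the Schwarz lemma,
\[
\|g(h')-g(h)\|\lesssim\sqrt\rho\,\|p\|_t .
\]
We have $\iota_0^*p(C_1t-h')\iota_0=((h'^*)^{-1}\iota_0)^*\,g(h')\,h'^{-1}\iota_0$, and similarly for $h$. Together with \eqref{source}, this gives
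\begin{equation}\label{traces}
\|\iota_0^*p(C_1t-h)\iota_0\|\le Ct^5\|p\|_t,\qquad
\big\|\iota_0^*\big(p(C_1t-h')-p(C_1t-h)\big)\iota_0\big\|\lesssim\sqrt\rho\,\|p\|_t .
\end{equation}
The operators $C_1t-h$ and $C_1t-h'$ are the compressions of $\xi(\bG)$ and $\xi(\bG+\bV)$, which raise the weight by at most one. The total degree of $p_1,\dots,p_r$ is at most $D/2$, so the compressions have no effect on the vacuum expectation. By Proposition~\ref{fock}(ii),
\[
\E\prod_{j\le r}\Tr p_j(\xi(\X_n^\circ))=\Big\la1,\prod_{j\le r}\big(\iota_0^*p_j(C_1t-h')\iota_0\big)\,1\Big\ra ,
\]
and likewise for $\G_n$ and $h$. The proposition follows from \eqref{traces} by telescoping. \qed

\subsection{Proof of Theorem~\ref{comparison}}

\subsubsection*{Step 1: A polynomial cutoff}
Let $Q=C_3n^{1/3}$, with $C_3$ so large that $|z|\le Q^2$ on $\Sigma_t$. Define $\theta$ by $\cos\theta=1+z/(2Q^2)$. The functions
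\[
\Theta_k(z)=\cos k\theta,\qquad
\mathcal D_k(z)=\frac1{2k+1}\sum_{|j|\le k}e^{\mathrm ij\theta}=\frac{\sin((k+\frac12)\theta)}{(2k+1)\sin(\theta/2)}
\]
are real polynomials of degree $k$ in $z$. Following Ingham's construction \cite{Ingham}, fix $a\in(0,1]$ and put
\[
\chi_n=\prod_{j\ge1}\mathcal D_{k_j}^2,\qquad k_j=\lfloor aQj^{-1-\kappa}\rfloor .
\]
This polynomial has degree at most $CQ$. It is nonnegative on $\R$, at least $1$ on $[0,\infty)$, and it converges locally uniformly as $n\to\infty$. For real $\theta$ we have $\mathcal D_k\ge1-k^2\theta^2/2$. So we can choose $a$ such that $\chi_n\ge1/2$ on the support of $f$.

For $z\in\Sigma_t$ take $\theta=2\arcsin(\sqrt{-z}/(2Q))$. Then
\[
|\theta|\le2,\qquad Q|\theta|\ge c|z|^{1/2},\qquad
Q|\Im\theta|\le C|\Im\sqrt{-z}|\le C\sqrt t+C\sqrt\rho\,|z|^{1/2}.
\]
Also $|\Theta_k|\le e^{k|\Im\theta|}$ and $|\mathcal D_k|\le e^{k|\Im\theta|}\min\{1,C/((2k+1)|\theta|)\}$. For $k=k_j$, this minimum is at most $1/e$ when $j\le(caQ|\theta|)^{1/(1+\kappa)}$. Hence, for $k\le sQ$,
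\[
|\Theta_k(z)\chi_n(z)|\le C\exp\Big(C(1+s)\big(\sqrt t+\sqrt\rho\,|z|^{1/2}\big)-c_a|z|^{1/(2+2\kappa)}\Big).
\]
On $\Sigma_t$ we have $\sqrt\rho\,|z|^{1/2}\le Cn^{-\kappa/6}|z|^{1/(2+2\kappa)}$. So, for fixed $s,t$ and large $n$,
\begin{equation}\label{cutoff}
\|\Theta_k\chi_n\|_t+\|z^2\chi_n\|_t\le C_a\exp\big(C(1+s)\sqrt t\big)\qquad(k\le sQ).
\end{equation}

\subsubsection*{Step 2: Identification of the correlation measures}
Let $\xi_1,\dots,\xi_n$ be the eigenvalues of $\xi(\G_n)$, and define a positive measure on $\R^r$ by
\[
\nu_n=\E\sum_{i_1,\dots,i_r}\chi_n(\xi_{i_1})\cdots\chi_n(\xi_{i_r})\,\delta_{(\xi_{i_1},\dots,\xi_{i_r})} .
\]
Define $\nu_n'$ in the same way from $\xi(\X_n^\circ)$. By Proposition~\ref{poly} and \eqref{cutoff}, these measures have bounded masses and bounded second moments. Consider a subsequence along which they converge weakly to $\nu$ and $\nu'$.

Fix $s_1,\dots,s_r\ge0$, and let $\Phi_n(x)=\prod_j\Theta_{\lfloor s_jQ\rfloor}(x_j)$. These functions converge locally uniformly to $\Phi(x)=\prod_j\cosh(s_j\sqrt{x_j})$. Apply Proposition~\ref{poly} with $t=C\sum_j(1+s_j)$, together with \eqref{cutoff} and the identity $2\Theta_k^2=1+\Theta_{2k}$. We obtain
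\[
\int\Phi_n\,d(\nu_n-\nu_n')\to0,\qquad
\limsup_n\int\Phi_n^2\,d(\nu_n+\nu_n')\le C_{a,r}\exp(C_rt^{3/2}).
\]
The second bound gives uniform integrability. Hence $\int\Phi\,d\nu=\int\Phi\,d\nu'$, and $\int\Phi^2\,d(\nu+\nu')\le C_{a,r}\exp(C_rt^{3/2})$.

For $b>0$ and $x\in\R$,
\[
e^{bx}=(\pi b)^{-1/2}\int_0^\infty e^{-s^2/(4b)}\cosh(s\sqrt x)\,ds .
\]
Since $3/2<2$, Fubini's theorem shows that $\nu$ and $\nu'$ have finite and equal Laplace transforms on $(0,\infty)^r$. Therefore $\nu=\nu'$.

The two moments in Theorem~\ref{comparison} are the integrals of $\prod_j(f/\chi_n)(x_j)$ with respect to $\nu_n'$ and $\nu_n$. These functions are continuous, uniformly bounded and locally uniformly convergent. So both moments are bounded and have the same limit along the subsequence. Every subsequence has a further subsequence of this kind, and the theorem follows. \qed

\appendix

\section{Proof of Lemma~\ref{transfer}}\label{apptransfer}

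For $E>E_n$, the matrix $M(E)$ is positive definite and decreasing in $E$. It satisfies the Dyson equation $M(E)^{-1}+Z_0+\cS(M(E))=EI$; see \cite{HT,Lehner}. Let $\cT_E(P)=\cS(M(E)PM(E))$. Differentiating, we find that the nonnegative matrix $P=-M(E)^{-1}M'(E)M(E)^{-1}$ satisfies $P=I+\cT_E(P)$. So the positive map $\cT_E$ has spectral radius less than one. Since $\cT_E(I)\ge c_0\tr(M(E)^2)I$, the first assertion follows.

Under (A2) the limit $M$ exists and solves the Dyson equation at $E_n$. As $E_n\le K+2\sqrt K$, we have $M^{-1}\le E_n-Z_0\le CI$. This proves \eqref{dyson}. Consequently $c\tr(P)I\le\cT(P)\le C\tr(P)I$ for $P\ge0$.

By Brouwer's theorem there is $\Pi\ge0$ with $\tr\Pi=1$ and $\cT(\Pi)=\lambda\Pi$ for some $\lambda>0$, and then $cI\le\Pi\le CI$. By continuity of the spectral radius, $\lambda\le1$. For small $s>0$, the matrix $M_s=M+sM\Pi M$ satisfies
\[
M_s^{-1}+Z_0+\cS(M_s)=E_nI-s(1-\lambda)\Pi+O(s^2).
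\]
Lehner's formula \cite{Lehner} states that $E_n=\inf_{P>0}\lambda_{\max}(P^{-1}+Z_0+\cS(P))$. It forces $\lambda=1$. Hence $\cT^k(I)\le C\Pi$, and $\varpi\circ\cT=\varpi$ because $\cS$ is symmetric for the trace.

The map $\tilde\cT(P)=\Pi^{-1/2}\cT(\Pi^{1/2}P\Pi^{1/2})\Pi^{-1/2}$ is unital, and $P\mapsto\tilde\cT(P)-c\tr(P)I$ is positive. So $\tilde\cT$ contracts the quantity $\lambda_{\max}(P)-\lambda_{\min}(P)$ by a factor $1-c$. Thus, for Hermitian $P$, the matrix $\cT^k(P)$ is within $Ce^{-ck}\|P\|$ of a multiple of $\Pi$. This gives the uniqueness of $\Pi$. Applying $\varpi$ gives the last assertion. \qed

\section{Regularity of the edge for stationary fields}\label{appregular}

We verify (A2) for the matrices $\X_n'$ of Section~\ref{fields}. As in \cite{AEK}, the idea is to turn an $L^2$ bound into a uniform bound by using the regularity of the covariance. Integrals over the circle $\mathbb T$ are normalized.

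Suppose that (A2) fails. Then, along a subsequence, there are $E^{(n)}>E_n$ with $E^{(n)}\to E$ such that $R_n=M(E^{(n)})$ satisfies $\|R_n\|\to\infty$. By the Dyson equation, $\lambda_{\max}(\cS(R_n))\to E$. By Lemma~\ref{transfer}, $\tr R_n^2\le C$. Hence the symbols
\[
\mathsf m_n(u,x)=\sum_j(R_n)_{k+j,k}\,e^{\mathrm ijx},\qquad k=\lceil un\rceil,
\]
are bounded in $L^2([0,1]\times\mathbb T)$. We may assume that they converge weakly to some $\mathsf m$. From the definition of $\X_n'$,
\[
\cS(R_n)_{kk'}=\frac1n\sum_{j\le k,\ j'\le k'}\varsigma'(k-k',j-j')(R_n)_{jj'}
+\frac1n\sum_{j>k,\ j'>k'}\varsigma'(j-j',k-k')(R_n)_{jj'}+r_{kk'} .
\]
The matrix $r$ collects the two other cases. By Young's inequality, $\|r\|_\HS\le C\|R_n\|_\HS/n\to0$.

Recall that $\varsigma'\to\varsigma$ in $\ell^1$, and that weak convergence in $L^2$ implies uniform convergence of primitives. It follows that $\cS(R_n)$ is within $o(1)$ in norm of the matrix whose $(k+j,k)$ entry is the $j$-th Fourier coefficient of $\alpha(k/n,\cdot)$, where
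\[
\alpha(u,x)=\int_0^u\!\!\int_{\mathbb T}s(x,y)\mathsf m(w,y)\,dy\,dw+\int_u^1\!\!\int_{\mathbb T}s(y,x)\mathsf m(w,y)\,dy\,dw .
\]
The function $\alpha$ is real, continuous, and uniformly Lipschitz in $x$. The largest eigenvalue of such a locally Toeplitz matrix tends to $\max\alpha$, as one sees by keeping finitely many diagonals and localizing with a slowly varying partition of unity. So $\max\alpha=E$. Passing to the limit in $(E^{(n)}-\cS(R_n))R_n=I$ gives $\mathsf m=1/(E-\alpha)$ almost everywhere, and we take this as the definition of $\mathsf m$.

Let $\mathcal U=\{u:\max_x\alpha(u,x)<E\}$, a relatively open proper subset of $[0,1]$. For $u\notin\mathcal U$, the Lipschitz bound gives $\int\mathsf m(u,x)^2dx=\infty$. So $\mathcal U$ is not empty. Let $J$ be one of its components, and put $g(u)=\int\mathsf m(u,x)\,dx$. Almost everywhere on $J$ we have $|\partial_u\alpha|\le Cg$, and therefore
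\[
|g'(u)|\le Cg(u)\int_{\mathbb T}\mathsf m(u,x)^2\,dx .
\]
Since $\mathsf m\in L^2$, the function $g$ is bounded on $J$. Hence $\alpha$ is Lipschitz on $\bar J\times\mathbb T$. Some endpoint $u_0$ of $J$ lies outside $\mathcal U$, so $\alpha(u_0,x_0)=E$ for some $x_0$. Then $\mathsf m(u,x)\ge c/(|u-u_0|+|x-x_0|)$ on $J\times\mathbb T$. This function is not square integrable, which is a contradiction. \qed

\begin{thebibliography}{99}\small
\bibitem{AC} A. Adhikari and Z. Che. Edge universality of correlated Gaussians. \emph{Electron. J. Probab.} 24, 2019.
\bibitem{AEK} O. Ajanki, L. Erd\H{o}s and T. Kr\"uger. Singularities of solutions to quadratic vector equations on the complex upper half-plane. \emph{Comm. Pure Appl. Math.} 70, 2017.
\bibitem{AEKS} J. Alt, L. Erd\H{o}s, T. Kr\"uger and D. Schr\"oder. Correlated random matrices: band rigidity and edge universality. \emph{Ann. Probab.} 48, 2020.
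\bibitem{BBvH} A. S. Bandeira, M. T. Boedihardjo and R. van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234, 2023.
\bibitem{BCSvH} A. S. Bandeira, G. Cipolloni, D. Schr\"oder and R. van Handel. Matrix concentration inequalities and free probability II. Two-sided bounds and applications. arXiv:2406.11453.
\bibitem{BDM} M. Banna, I.-M. Dabo and F. Merlev\`ede. Spectral universality for matrices with non-linear correlated entries. arXiv:2609.39793.
\bibitem{Biane} P. Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} 46, 1997.
\bibitem{BvH} T. Brailovskaya and R. van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34, 2024.
\bibitem{CP} M. Crouzeix and C. Palencia. The numerical range is a $(1+\sqrt2)$-spectral set. \emph{SIAM J. Matrix Anal. Appl.} 38, 2017.
\bibitem{EKYY} L. Erd\H{o}s, A. Knowles, H.-T. Yau and J. Yin. Spectral statistics of Erd\H{o}s--R\'enyi graphs II: eigenvalue spacing and the extreme eigenvalues. \emph{Comm. Math. Phys.} 314, 2012.
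\bibitem{EYY} L. Erd\H{o}s, H.-T. Yau and J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. \emph{Adv. Math.} 229, 2012.
\bibitem{FMN} V. F\'eray, P.-L. M\'eliot and A. Nikeghbali. \emph{Mod-$\phi$ Convergence: Normality Zones and Precise Deviations}. Springer, 2016.
\bibitem{FR} P. J. Forrester and E. M. Rains. Interrelationships between orthogonal, unitary and symplectic matrix ensembles. In \emph{Random Matrix Models and Their Applications}, MSRI Publ. 40, 2001.
\bibitem{HT} U. Haagerup and S. Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162, 2005.
\bibitem{HMY} J. Huang, T. McKenzie and H.-T. Yau. Ramanujan property and edge universality of random regular graphs. arXiv:2412.20263.
\bibitem{HP} R. L. Hudson and K. R. Parthasarathy. Quantum Ito's formula and stochastic evolutions. \emph{Comm. Math. Phys.} 93, 1984.
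\bibitem{Ingham} A. E. Ingham. A note on Fourier transforms. \emph{J. London Math. Soc.} 9, 1934.
\bibitem{LSdeformed} J. O. Lee and K. Schnelli. Edge universality for deformed Wigner matrices. \emph{Rev. Math. Phys.} 27, 2015.
\bibitem{LSsparse} J. O. Lee and K. Schnelli. Local law and Tracy--Widom limit for sparse random matrices. \emph{Probab. Theory Related Fields} 171, 2018.
\bibitem{LeeYin} J. O. Lee and J. Yin. A necessary and sufficient condition for edge universality of Wigner matrices. \emph{Duke Math. J.} 163, 2014.
\bibitem{Lehner} F. Lehner. Computing norms of free operators with matrix coefficients. \emph{Amer. J. Math.} 121, 1999.
\bibitem{Sodin} S. Sodin. The spectral edge of some random band matrices. \emph{Ann. of Math.} 172, 2010.
\bibitem{Soshnikov} A. Soshnikov. Universality at the edge of the spectrum in Wigner random matrices. \emph{Comm. Math. Phys.} 207, 1999.
\bibitem{Tropp} J. A. Tropp. Universality laws for random matrices via exchangeable counterparts. arXiv:2603.05803.
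\bibitem{VWS} A. Van Werde and J. Sanders. Sharp concentration for sums of matrices with Markovian dependence through universality. arXiv:2307.11632.
\end{thebibliography}

\end{document}
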